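\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{times}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\dep}{\mathrm{dep}}
\newcommand{\Inn}{\mathrm{in}}
\newcommand{\Out}{\mathrm{out}}
\newcommand{\Near}{\mathrm{near}}

\begin{document}

\title{A Monge Algorithm for Online Multi-Level Aggregation\\
with Ratio Polylogarithmic in the Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A deterministic online algorithm for multi-level aggregation on a weighted tree
of depth $D$ is given, with competitive ratio $O(\log^5 D\,\log\log D)$. Earlier
bounds grow at least linearly with $D$, even when the requests only have
deadlines. The algorithm pays for nodes in advance by a Monge-type rule and
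passes the amounts on to relays at dyadic depths. Arbitrary waiting costs are
covered by an online reduction to deadlines that loses a constant factor. On any
tree with $n$ leaves, this yields the ratio $O((\log\log n)^6)$ in place of
$O(\log n)$.
\end{abstract}

\section{Introduction}
Multi-level aggregation \cite{bie16} is a basic model for the conflict between
serving requests promptly and serving them together. Requests appear over time
at the nodes of a weighted rooted tree. A service buys a subtree that contains
the root and satisfies all requests waiting in it. Trees of depth $1$ give the
TCP acknowledgment problem \cite{dgs01}, trees of depth $2$ give online joint
replenishment \cite{bklms08}, and deeper trees describe supply chains and sensor
networks (see, \emph{e.g.}, \cite{bec09}).

The first competitive algorithm for every depth $D$ is due to Bienkowski
\emph{et al.}~\cite{bie16} and has ratio $O(D^42^D)$. For requests with
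deadlines, Buchbinder \emph{et al.}~\cite{bfnt17} obtained $O(D)$ and
McMahan~\cite{mcm21} obtained $D$. For general waiting costs, Azar and Touitou
obtained $O(D^2)$ \cite{at19}, and a ratio logarithmic in the size of the tree
\cite{at20}. Turoczy and Lin~\cite{tl25} gave a bound for deadlines that is
linear in the caterpillar dimension. On the other side, the lower bounds known to
us are small constants \cite{bie21}. How the ratio must depend on $D$ is the main
question raised by this line of work. To our knowledge, it has been open whether
any ratio $o(D)$ is possible, even for deadlines and with randomization.

We show that it is, and that a deterministic algorithm achieves a ratio
polylogarithmic in $D$ for arbitrary waiting costs. We do not decide whether a
constant ratio is possible, and we have not optimized the constants or the
exponent.

Our method resembles the treatment of the discrete Choquet integral by
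Faigle and Grabisch~\cite{fg11}. They run a Monge algorithm along a fixed order
on a set system, test its output against packing bounds for simple valuations,
and pass to general valuations by linearity. The cost of a service is also a sum
of simple valuations, one for each node. We let every node run its own Monge
algorithm along the order of the deadlines, and we compare the number of runs
with a packing of intervals at that node. The difficulty is that $D$ ancestors
may all pay for the same node, one after the other. We therefore let a payment to
a distant node finance a further Monge run, issued from a depth that is divisible
by a higher power of $2$. An amount can be passed on only $\log_2 D$ times in
this way.

Section~2 introduces the model and the packing bound. Section~3 describes the
algorithm for deadlines, and Section~4 proves its competitive ratio. Section~5
extends the result to general waiting costs and to trees of unbounded depth. All
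proofs are self-contained.

\section{Fundamental notions}
We fix a finite tree with root $\rho$ and node weights $w_u>0$. We write
$z\preceq u$ if $z$ lies in the subtree rooted at $u$, and $z\prec u$ if moreover
$z\neq u$. The path from $\rho$ to $u$ is $P(u)$, and $\dep(u):=|P(u)|$ is its
number of nodes. The largest depth is $D$, and we put
$$
L:=\lfloor\log_2 D\rfloor+1 .
$$

\subsection{Requests and services}
A \emph{request} $r$ has a node $z_r$, a release time $a_r$ and a \emph{waiting
cost} $\omega_r:[a_r,\infty)\to[0,\infty]$. The function $\omega_r$ is
non-decreasing and left-continuous, vanishes at $a_r$ and tends to $\infty$. We
say that $r$ is \emph{below} $u$ if $z_r\preceq u$. A request is \emph{pending}
from its release until it is served.

A \emph{service} at time $t$ is a subtree $S\ni\rho$. It costs
$w(S)=\sum_{u\in S}w_u$ and serves every pending request $r$ with $z_r\in S$,
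which adds the cost $\omega_r(t)$. An instance has finitely many requests, all of
which must be served, and $\OPT$ is the least total cost. As usual for this
problem, an online algorithm knows the tree, learns $(z_r,\omega_r)$ at time
$a_r$, and may serve $r$ at that same time. It is \emph{$\gamma$-competitive} if
its cost never exceeds $\gamma\cdot\OPT$.

The request $r$ has the \emph{deadline} $d_r$ if $\omega_r$ is $0$ on $[a_r,d_r]$
and $\infty$ afterwards. Until the end of Section~4, all requests have deadlines.
Among simultaneous events we place the releases first, and then the deadlines in
the order of release. This does not change which intervals $[a_r,d_r]$ intersect,
and our algorithm only compares times. So we may assume that all release times
and deadlines are distinct.

\subsection{Simple valuations and packings}
The cheapest service for a set $R$ of requests costs $\sum_u w_u\zeta^u(R)$,
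where $\zeta^u(R)=1$ if some member of $R$ is below $u$, and $\zeta^u(R)=0$
otherwise. Each $\zeta^u$ has its own lower bound. Let $n_u$ be the largest number
of pairwise disjoint intervals $[a_r,d_r]$ of requests below $u$. Every feasible
schedule buys $u$ at least $n_u$ times, whence
\begin{equation}\label{eq.packing}
\Lambda:=\sum_u w_un_u\;\leq\;\OPT .
\end{equation}

We call a time interval \emph{quiet for $u$} if it contains the interval
$[a_r,d_r]$ of no request below $u$. This property passes to subintervals and to
all nodes $z\preceq u$.

\begin{remark}
Regard the intervals of the requests below $u$ as a trivially ordered set system.
Then $w_un_u$ is the integral, in the sense of \cite{fg11}, of the constant
weighting $w_u$ with respect to the valuation $1$. Node-by-node bounds of this
kind are also used in offline approximation for deadlines (see \cite{bie21}).
\end{remark}

\subsection{Scales and relays}
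The \emph{scale} $\nu(y)\in\{0,\ldots,L-1\}$ of a node $y$ is the largest $j$ such
that $2^j$ divides $\dep(y)$. A node $z\prec y$ is \emph{near} $y$ if
$$
\dep(z)-\dep(y)\leq 2^{\nu(y)} .
$$
If $z\prec y$ is not near $y$, the \emph{relay} of $(y,z)$ is the node of largest
scale strictly between $y$ and $z$. It is unique, because two depths of equal
scale are separated by a depth of larger scale.

\begin{lemma}\label{l.relay}
Every node is near at most $L$ nodes. If $x$ is the relay of $(y,z)$, then
$\nu(x)>\nu(y)$ and $z$ is near $x$.
\end{lemma}
\begin{proof}
If $z$ is near $y$, then $\dep(y)$ is the largest multiple of $2^{\nu(y)}$ smaller
than $\dep(z)$. So $y$ is determined by $z$ and $\nu(y)$.

If $z\prec y$ is not near $y$, the node of depth $\dep(y)+2^{\nu(y)}$ on $P(z)$ lies
strictly between $y$ and $z$ and has larger scale than $y$. Hence
$\nu(x)>\nu(y)$. If $z$ were not near $x$, the same argument would contradict the
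maximality of $\nu(x)$.
\end{proof}

\section{The Monge algorithm}
The algorithm keeps four numbers at every node $u$: a \emph{load}
$\kappa_u\in[0,w_u]$, an \emph{alarm} $e_u$, a \emph{balance} $\beta_u$ and an
\emph{expenditure} $\sigma_u$. Initially $e_u=\infty$ and the other three are $0$.
The load is the part of the next purchase of $u$ that has already been paid, and
$u$ is \emph{full} if $\kappa_u=w_u$.

A released request $r$ below $y$ is \emph{clear at $y$} if it has been served, or
if all nodes $z\prec y$ of $P(z_r)$ are full. It is then also clear at every node
$u$ with $z_r\preceq u\preceq y$.

\subsection{Monge steps}
A node $y$ spends a budget $b>0$ as follows.

\bigskip
\textsc{Monge Step MS$(y,b)$:}
\begin{itemize}
\item[(M1)] If all pending requests below $y$ are clear at $y$, stop and return
$H=\infty$. Otherwise let $r$ be the one with earliest deadline that is not, and
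let $z\prec y$ be the highest node of $P(z_r)$ that is not full;
\item[(M2)] \emph{Pay} the amount $\delta=\min\{b,w_z-\kappa_z\}$ \emph{into $z$ for
$r$}: set $\kappa_z\leftarrow\kappa_z+\delta$ and $b\leftarrow b-\delta$. If $z$ is
not near $y$, give the \emph{bonus} $\delta$ to the relay $x$ of $(y,z)$: set
$\beta_x\leftarrow\beta_x+\delta$;
\item[(M3)] If $b=0$, stop and return $H=d_r$. Otherwise go to (M1).
\end{itemize}

We call $H$ the \emph{horizon} of the step. Three properties are immediate.
\begin{itemize}
\item[(H1)] After the step, every released request $r$ below $y$ with $d_r<H$ is
clear at $y$.
\item[(H2)] The step pays only for requests $r$ with $d_r\leq H$.
\item[(H3)] If $H<\infty$, the whole budget is paid out, and $H$ is the deadline of
a request that was not clear at $y$ before the step.
\end{itemize}

\begin{remark}
The step is the north-west corner rule with a single supply $b$. For a set $R$ of
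pending requests below $y$, let $v(R)$ be the minimum of $b$ and the amount needed
to make $R$ clear at $y$. If $p_r$ is the amount paid for $r$, then
$\sum_r f_rp_r$ is the Choquet integral $\int f\,dv$ for every weighting $f\geq0$
that decreases with the deadline.
\end{remark}

\subsection{The online algorithm}
We fix the parameters
$$
\eta:=\frac1{8L^2}\qquad\mbox{and}\qquad c:=144\,L^3\ln(8L).
$$
When a request $r$ is released, the algorithm sets $e_u\leftarrow\min\{e_u,d_r\}$
for all $u\in P(z_r)$. At every time $t$ that is the deadline of a released
request, served or not, it performs the following round.

\bigskip
\textsc{Round at Time $t$:}
\begin{itemize}
\item[(A1)] For all nodes $u$ with $e_u=t$, by decreasing depth, perform a
\emph{cut}: set $\kappa_u\leftarrow w_u$ and $\beta_u,\sigma_u\leftarrow0$, run
MS$(u,cw_u)$, and set $e_u$ to its horizon;
\item[(A2)] For all nodes $y$, by increasing depth, test whether $\beta_y>0$ and
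$\beta_y\geq\eta\sigma_y$. If so, perform a \emph{batch}: run MS$(y,\beta_y)$, then
set $\sigma_y\leftarrow\sigma_y+\beta_y$ and $\beta_y\leftarrow0$;
\item[(A3)] Let $S$ be the union of those paths $P(z_r)$ of pending requests that
consist of full nodes. If $S\neq\emptyset$, buy $S$ and set $\kappa_u\leftarrow0$
for all $u\in S$.
\end{itemize}

The times $s_1<\cdots<s_p$ of the cuts of $u$ divide the time axis into the
\emph{windows} $(-\infty,s_1),[s_1,s_2),\ldots,[s_p,\infty)$ of $u$. Within a round,
a cut of $u$ precedes all payments into $u$ and all bonuses to $u$, and these
precede the test of $u$ in (A2).

\begin{remark}
Budgets proportional to the node weight, spent on the most urgent requests, go
back to \cite{bie16,bfnt17}. Counters for partial payments are used in
\cite{at19,mcm21}. The pattern of the relays is that of Fenwick's binary indexed
tree \cite{fen94}. What we add are the bonuses, their batching, and alarms that
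let a node spend its budget whether or not it is being bought.
\end{remark}

\begin{lemma}\label{l.invariant}
Let $r$ be a request below $u$.
\begin{itemize}
\item[(a)] Once $r$ is clear at $u$, it remains so.
\item[(b)] Whenever $r$ is pending and $d_r<e_u$, all nodes $z\preceq u$ of $P(z_r)$
are full.
\end{itemize}
\end{lemma}
\begin{proof}
A load drops only in (A3), and only at a node $z$ for which all of $P(z)$ is full.
Suppose that a final segment of $P(z_r)$ is full and that a load in this segment
drops. Then all of $P(z_r)$ was full, and so $r$ is served. This proves (a).

In (b), $r$ was released before the latest cut of $u$, since otherwise
$e_u\leq d_r$. The alarm has not increased since that cut, so its step had a
horizon larger than $d_r$. The cut filled $u$, and by (H1) it made $r$ clear at $u$.
As $r$ is still pending, none of these loads has dropped.
\end{proof}

\begin{lemma}\label{l.feasible}
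Every request is served by its deadline. If a step of $y$ at time $t$ pays into $z$
for $r$, then for every node $u$ with $z\preceq u\prec y$ the window of $u$
containing $t$ ends no later than $d_r$.
\end{lemma}
\begin{proof}
Just before the payment $z$ is not full, so Lemma~\ref{l.invariant}(b) gives
$e_u\leq d_r$.

We show by induction that all alarms exceed $t$ after (A1). A finite alarm is
always a deadline, so all alarms are at least $t$ when the round begins. When $y$ is
cut, all $z\prec y$ already have $e_z>t$. Its step therefore pays only for requests
with $d_r>t$, and its horizon exceeds $t$.

Consequently $t<e_u\leq d_r$ at the moment of the payment, and the next cut of $u$
lies in $(t,d_r]$. Moreover, a pending request with deadline $t<e_\rho$ has a full
path by Lemma~\ref{l.invariant}(b), and is served in (A3).
\end{proof}

Give each cut of $u$ the weight $w_u$, and let $Z$ be the total weight of all cuts.

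\begin{proposition}\label{p.cost}
The sum of all payments, and hence the sum of all bonuses, is at most $LcZ$. The
algorithm has cost at most $(1+Lc)Z$.
\end{proposition}
\begin{proof}
Consider the nodes of scale $j$. Let $I_j$ be the total budget of their cuts, $B_j$
the total bonus they receive, and $Q_j$ the total amount paid by their steps. Then
$Q_j\leq I_j+B_j$. Bonuses go to larger scales by Lemma~\ref{l.relay}, so
$$
\sum_{i\leq j}B_i\;\leq\;\sum_{i<j}Q_i\;\leq\;\sum_{i<j}(I_i+B_i).
$$
Hence $B_j\leq\sum_{i<j}I_i$ and $Q_j\leq\sum_{i\leq j}I_i\leq cZ$ for each of the $L$
scales. The cost of a service equals the load it removes. Load is added only by
payments, and by the cuts filling their own nodes, which adds at most $Z$.
\end{proof}

\section{Counting the cuts}
It remains to compare $Z$ with $\Lambda$. The packing bound pays for all cuts except
those that lie deep inside a quiet interval. We show that the latter carry at most
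half of the total weight. The notions of this section refer to the completed run
and are not known to the algorithm.

\subsection{Clean cuts}
Let $s_1<\cdots<s_p$ be the cuts of $u$. The cut $s_i$ is \emph{clean} if
$3L<i\leq p-3L$ and $[s_{i-3L},s_{i+3L}]$ is quiet for $u$. We then call
$[s_i,s_{i+1}]$ a \emph{clean interval} of $u$. Let $Z^*$ be the total weight of the
clean cuts.

The step of a clean cut $s_i$ has horizon $s_{i+1}$. Otherwise $s_{i+1}$ would be the
deadline of a request below $u$ released after $s_i$.

\begin{lemma}\label{l.dirty}
$Z-Z^*\leq13L\Lambda$.
\end{lemma}
\begin{proof}
For indices $i$ in one residue class modulo $6L+1$, the intervals
$[s_{i-3L},s_{i+3L}]$ are disjoint. So at most $n_u$ of them fail to be quiet for $u$.
Thus $u$ has at most $6L+(6L+1)n_u$ cuts that are not clean. If $u$ has a cut at all,
then $n_u\geq1$, and this number is at most $13Ln_u$.
\end{proof}

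The next lemma says that a step of $y$ suppresses the cuts of the nodes below it.

\begin{lemma}\label{l.capture}
Let a step of $y$ at time $t$ have horizon $H$. Let $u\preceq y$ and $t<H'\leq H$, and
assume that $[t,H']$ is quiet for $u$. Then $u$ has at most one cut in the open
interval $(t,H')$.
\end{lemma}
\begin{proof}
Suppose that $s<s'$ are consecutive cuts of $u$ in $(t,H')$. Then $s'=d_r$ for a
request $r$ below $u$, and either $r$ was released after $s$, or $s'$ is the horizon of
the cut at $s$. Quietness gives $a_r<t$, so the second case holds. By (H3), $r$ was not
clear at $u$ just before the step at time $s$. But $a_r<t$ and $d_r<H$, so $r$ has been
clear at $y$, and hence at $u$, since time $t$ by (H1) and
Lemma~\ref{l.invariant}(a). This is a contradiction.
\end{proof}

We measure time at a node $y$ by the clean intervals on its path. Put
$$
\varphi_y(t):=\max\Big(\{t\}\cup\{s'\mid [s,s']\mbox{ is a clean interval of some }
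u\succeq y,\ s\leq t\}\Big).
$$
The map $\varphi_y$ is non-decreasing and satisfies $\varphi_y(t)\geq t$. Moreover,
$\varphi_z\geq\varphi_y$ if $z\preceq y$. The iterates $\varphi_y^k$ inherit these
properties.

\begin{lemma}\label{l.quiet}
The interval $[t,\varphi_y^L(t)]$ is quiet for $y$, for all $y$ and $t$.
\end{lemma}
\begin{proof}
A single point is quiet, so assume $\varphi_y(t)>t$. Whenever $\varphi_y(\tau)>\tau$,
the interval $[\tau,\varphi_y(\tau)]$ lies in a clean interval of a node of $P(y)$.
Hence $[t,\varphi_y^L(t)]$ lies in an interval $J$ that is the union of at most $L$ such
clean intervals. Among them, choose one whose node $u$ is deepest, say $[s_i,s_{i+1}]$.

Each of these clean intervals is quiet for $u$, and runs from the time of a step of
some node $u'\succeq u$ to the horizon of that step. By Lemma~\ref{l.capture}, it
contains at most three cuts of $u$, counting its endpoints. So $J$ contains at most
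$3L$ cuts of $u$, one of which is $s_i$. It follows that
$J\subseteq[s_{i-3L},s_{i+3L}]$. This interval is quiet for $u$, and hence for $y$.
\end{proof}

\subsection{Short steps}
A step of $y$ at time $t$ is \emph{short} if its horizon satisfies
$$
H\leq\varphi_y^{\,\nu(y)+1}(t).
$$
The step of a clean cut is short. By (H3), a short step pays out its whole budget.

For a window $W$ of a node $y$, we use the following quantities, all of them taken
over the rounds in $W$:
\begin{itemize}
\item $B(W)$ is the total bonus that $y$ receives;
\item $\Inn(W)$ is the bonus that $y$ receives from short steps;
\item $\Out(W)$ is the amount paid by the short batches of $y$;
\item $\Near(W)$ is the amount that short steps of $y$ pay into nodes near $y$;
\item $U(W)$ is the weight of the set of nodes $z$ near $y$ that receive a payment
from a short step of some node $y'\succeq y$.
\end{itemize}
Note that $\sigma_y\leq B(W)$ throughout $W$. Sums over $W$ run over all windows of
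all nodes.

\begin{lemma}\label{l.union}
$\sum_W U(W)\leq2LZ$.
\end{lemma}
\begin{proof}
For each window $W$ and each node $z$ counted in $U(W)$, fix the time of one payment
that witnesses this. By Lemma~\ref{l.feasible}, the window of $z$ containing that
time ends with a cut of $z$. Charge $w_z$ to this cut.

Fix a cut of $z$ at time $e$ and a node $y$ such that $z$ is near $y$. Among the windows
of $y$ that charge this cut, let $t$ be the earliest witness time. Then all their witness
times lie in $[t,e)$. The witness at $t$ belongs to a short step of some $y'\succeq y$.
By Lemma~\ref{l.feasible} and (H2), its horizon satisfies $e\leq H\leq\varphi_y^L(t)$.
So $[t,e]$ is quiet for $y$ by Lemma~\ref{l.quiet}, and $y$ has at most one cut in
$(t,e)$ by Lemma~\ref{l.capture}. Hence at most two windows of $y$ charge the cut. By
Lemma~\ref{l.relay}, there are at most $L$ choices for $y$.
\end{proof}

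Because the batches grow geometrically, a node cannot spend much of its bonus on
paying for the same near nodes again.

\begin{lemma}\label{l.near}
Every window $W$ satisfies
$$
\Near(W)\leq\frac{B(W)}{8L}+\big(2+16L^2\ln(8L)\big)\,U(W).
$$
\end{lemma}
\begin{proof}
Let $W$ be a window of $y$. The batches in $W$ that leave $\sigma_y\leq B(W)/(8L)$
have total budget at most $B(W)/(8L)$. Every batch multiplies $\sigma_y$ by at least
$1+\eta$. So the number of the other batches is at most
$$
1+\frac{\ln(8L)}{\ln(1+\eta)}\leq1+\frac{2\ln(8L)}{\eta}=1+16L^2\ln(8L).
$$
The only further step of $y$ in $W$ is that of the cut opening $W$, if there is one. A
single step pays at most $w_z$ into a node $z$, so it contributes at most $U(W)$ to
$\Near(W)$.
\end{proof}

We come to the main estimate. Up to a small error, a relay spends in short steps at
least as much as it receives from short steps.

\begin{lemma}\label{l.flow}
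Every window $W$ satisfies
$$
\Inn(W)\leq\Out(W)+\frac{B(W)}{8L}+L\,U(W).
$$
\end{lemma}
\begin{proof}
Let $W$ be a window of $y$ with end $e$, and put $j=\nu(y)$ and $\varphi=\varphi_y$. Let
$T$ be the set of times in $W$ at which $y$ receives a bonus from a short step.

Such a bonus at time $t$ comes from a step of a node $y'\succ y$ that pays into a node
$z\prec y$ for a request $r$. By Lemma~\ref{l.relay}, $\nu(y')+1\leq j$ and $z$ is near
$y$. Lemma~\ref{l.feasible} and (H2) give
\begin{equation}\label{eq.reach}
t<e\leq d_r\leq\varphi^j(t).
\end{equation}
For $t\in T$, let $i(t)\in\{1,\ldots,j\}$ be the least $i$ with $\varphi^i(t)\geq e$.
Since $i(t)$ is non-increasing in $t$, its level sets split $T$ into at most $L$
consecutive groups. Consider one group, with first time $t_1$ and last time $t_2$.

\medskip
\textsc{Claim:} Every batch of $y$ at a time $t\in[t_1,t_2)$ is short.

\medskip
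With $i=i(t_1)=i(t_2)$ we have $\varphi^{i-1}(t_2)<e\leq\varphi^{i-1}(\varphi(t_1))$, and
therefore $t_2<\varphi(t_1)$. Take $r$ and $z$ as above for a bonus at time $t_2$. By
(\ref{eq.reach}),
$$
d_r\leq\varphi^j(t_2)\leq\varphi^{j+1}(t_1).
$$
Since $j+1\leq L$, Lemma~\ref{l.quiet} shows that $r$ was released before $t_1$. Just
before the payment into $z$ at time $t_2$, the request $r$ is not clear at $y$. By
Lemma~\ref{l.invariant}(a), it was not clear at $y$ after the batch at time $t$ either.
So (H1) shows that the horizon of this batch is at most
$d_r\leq\varphi^{j+1}(t_1)\leq\varphi^{j+1}(t)$. This proves the Claim.

\medskip
If $t_1<t_2$, then $y$ has no cut in $(t_1,t_2]$. Every bonus received during $[t_1,t_2)$
is therefore either paid out by one of these short batches, or is still in the balance
when the round at $t_2$ begins. By (A2), that balance is at most
$\eta\sigma_y\leq\eta B(W)$. In the round at $t_2$ itself, each node $z$ receives payments
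of at most $w_z$, so the bonus from short steps is at most $U(W)$.

The intervals $[t_1,t_2)$ of different groups are disjoint. Summing over the groups
gives $\Inn(W)\leq\Out(W)+L(\eta B(W)+U(W))$, as required.
\end{proof}

\subsection{The competitive ratio}
Put $\gamma_D:=26L(1+Lc)$, so that $\gamma_D=O(\log^5D\,\log\log D)$ as $D\to\infty$.

\begin{theorem}\label{t.deadlines}
On every instance with deadlines, the online algorithm serves all requests in time
and has cost at most $\gamma_D\Lambda\leq\gamma_D\,\OPT$.
\end{theorem}
\begin{proof}
We count the total amount $G$ paid by short steps in two ways. The short steps include
those of the clean cuts and the short batches, so
$$
G\geq cZ^*+\sum_W\Out(W).
$$
Every payment either goes into a node near the paying node, or creates an equal bonus.
So
$$
G=\sum_W\Near(W)+\sum_W\Inn(W).
$$
By Lemmas~\ref{l.near} and~\ref{l.flow}, and since $L+2\leq2L^2\ln(8L)$, we obtain
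$$
cZ^*\;\leq\;\frac1{4L}\sum_WB(W)+18L^2\ln(8L)\sum_WU(W).
$$
The first term is at most $cZ/4$ by Proposition~\ref{p.cost}. The second is at most
$36L^3\ln(8L)\,Z=cZ/4$ by Lemma~\ref{l.union}. Hence $Z^*\leq Z/2$, and
Lemma~\ref{l.dirty} gives $Z\leq26L\Lambda$. The Theorem now follows from
Lemma~\ref{l.feasible}, Proposition~\ref{p.cost} and (\ref{eq.packing}).
\end{proof}

\section{General aggregation problems}
\subsection{Arbitrary waiting costs}
We now turn waiting costs into deadlines, online. The first step is the familiar one of
replacing a waiting cost by finitely many penalties.

Let $r$ be the $j$th request released, and put $\varepsilon_r:=2^{-j}w_\rho$. Let $k$ be
the least integer with $2^k\varepsilon_r>w(P(z_r))$. For $i=0,\ldots,k$, create an
\emph{atom} of $r$ with \emph{mass} $2^i\varepsilon_r$ and \emph{due date}
$$
d_{r,i}:=\max\{t\geq a_r\mid\omega_r(t)\leq2^i\varepsilon_r\}.
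$$
Let $\tilde\omega_r(t)$ be the total mass of the atoms of $r$ that are due strictly before
$t$. Summing a geometric series, we find
\begin{equation}\label{eq.rounding}
\tilde\omega_r(t)\leq2\omega_r(t)\ \mbox{ for all $t\geq a_r$},\qquad
\omega_r(t)\leq\varepsilon_r+\tilde\omega_r(t)\ \mbox{ for $a_r\leq t\leq d_{r,k}$}.
\end{equation}

Every node $u$ gets a \emph{store} of capacity $w_u$, which is unrelated to its load. The
mass of an atom of $r$ may be divided among the stores on $P(z_r)$. When a request is
released, the mass of its atoms is declared \emph{loose}, and the following procedure is
run.

\bigskip
\textsc{Storage Algorithm:}
\begin{itemize}
\item[(S1)] If there is no loose mass, stop. Otherwise take an atom with loose mass whose
due date $d$ is earliest, and let $r$ be its request;
\item[(S2)] Put as much of its loose mass as possible into the stores on $P(z_r)$. Use free
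room, and also replace stored mass of due date later than $d$. Replaced mass becomes
loose;
\item[(S3)] If loose mass of the atom remains, discard it, and \emph{issue} a request at
$z_r$ with the present time as release time and with deadline $d$. Go to (S1).
\end{itemize}

A run treats each atom at most once, since replaced mass is due strictly later. At its
due date, after the releases of that time, the stored mass of an atom \emph{expires} and
leaves the stores. Services have no effect on the stores.

The online algorithm for waiting costs passes the issued requests to the algorithm of
Section~3 and buys the same subtrees. Let $X_u$ be the total mass that expires in the
store of $u$, and let $X:=\sum_uX_u$.

\begin{lemma}\label{l.store}
Let $\Lambda$ be the packing bound of the issued requests, and let $\OPT$ be the optimum
of the original instance. Then $\Lambda\leq X\leq2\,\OPT$.
\end{lemma}
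\begin{proof}
Suppose that a request below $u$ with deadline $d$ is issued at time $t$. At that moment,
the store of $u$ is completely filled with mass due no later than $d$. Such mass leaves the
store only by expiring, or in exchange for an equal amount that is due earlier. So mass at
least $w_u$ expires at $u$ during $[t,d]$. Summing over disjoint intervals gives
$w_un_u\leq X_u$, and hence $\Lambda\leq X$.

Next fix an optimal schedule. The atoms that are due strictly before this schedule serves
their requests have total mass at most twice its waiting cost, by (\ref{eq.rounding}).
Assign each of the other atoms to the service that serves its request.

Consider a service $S$ at time $t$ and an atom assigned to it. The atom has been created by
time $t$ and is not due before $t$. Discarded mass never returns. So the mass of the atom
that eventually expires is at most its stored mass after the releases of time $t$. This mass
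lies in the stores of $S$, because $S$ contains the path of the request. The atoms assigned
to $S$ thus contribute at most $w(S)$ to $X$. Summing over the services gives
$X\leq2\,\OPT$.
\end{proof}

\begin{theorem}\label{t.general}
Multi-level aggregation with arbitrary waiting costs on a tree of depth $D$ has a
deterministic online algorithm with competitive ratio
$$
2\gamma_D+3=O(\log^5D\,\log\log D).
$$
\end{theorem}
\begin{proof}
By Theorem~\ref{t.deadlines} and Lemma~\ref{l.store}, the services cost at most
$2\gamma_D\,\OPT$.

If any mass of an atom of $r$ is discarded, the issued request forces a service that serves
$r$ by the due date of that atom. This happens for the last atom of $r$, whose mass exceeds
$w(P(z_r))$. So $r$ is served at a time $t\leq d_{r,k}$, and every atom of $r$ due before $t$
expires with its entire mass. By (\ref{eq.rounding}), the total waiting cost is at most
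$$
\sum_r\varepsilon_r+X\leq w_\rho+2\,\OPT .
$$
Since $w_\rho\leq\OPT$ for a non-empty instance, the Theorem follows.
\end{proof}

\subsection{Trees of large depth}
Partition the nodes into downward paths so that every path from the root meets at most $h$
of them. The least possible $h$ is the \emph{caterpillar dimension}. For a tree with $n$
leaves one has $h\leq1+\log_2n$: always continue a path into a child with the most leaves
below it, as in the heavy path decomposition \cite{st83}.

\begin{corollary}\label{c.leaves}
Multi-level aggregation with arbitrary waiting costs has a deterministic online algorithm
with competitive ratio $4(2\gamma_{h+1}+3)$. On trees with $n$ leaves, of any depth, this
ratio is $O((\log\log n)^6)$.
\end{corollary}
\begin{proof}
For a node $z$ on the path $Q$ of the partition, put $\ell(z):=w(Q\cap P(z))$ and
$\pi(z):=(Q,\lceil\log_2\ell(z)\rceil)$. Form a tree on the pairs $\pi(z)$, with root
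$\pi(\rho)$, in which $(Q,i)$ has weight $2^i$. If $\rho\notin Q$, the parent of $(Q,i)$ is
the image of the parent of the top node of $Q$. If $\rho\in Q$ and $(Q,i)\neq\pi(\rho)$, its
parent is $\pi(\rho)$. The new tree has depth at most $h+1$.

Let $A$ be a non-empty set of nodes, and let $S$ and $S'$ be the smallest services
containing $A$ and $\pi(A)$. If $S$ misses $Q$, then $S'$ contains no pair $(Q,i)$. Otherwise
let $z$ be the lowest node of $S\cap Q$. Then $z$ lies in $A$ or is the parent of the top node
of another path that meets $S$. So $S'$ contains $\pi(z)$, and it contains no pair $(Q,i)$
with larger $i$. The pairs $(Q,i)$ in $S'$ therefore weigh between $\ell(z)=w(S\cap Q)$ and
$4\ell(z)$ in total. Hence $w(S)\leq w(S')\leq4w(S)$.

Now move every request $r$ to $\pi(z_r)$, which multiplies the optimum by at most $4$. Run
the algorithm of Theorem~\ref{t.general} on the new tree, and serve the same sets of requests
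at the same times in the original tree. This does not increase the cost.
\end{proof}

\begin{remark}
Rounding distances to powers of $2$ is the usual device for aggregation on a single path
(see \cite{bie21}). The caterpillar dimension was used as a parameter for this problem in
\cite{tl25}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{at19}
Y.~Azar and N.~Touitou.
General framework for metric optimization problems with delay or with deadlines.
In \emph{Proc.\ FOCS}, 2019.

\bibitem{at20}
Y.~Azar and N.~Touitou.
Beyond tree embeddings -- a deterministic framework for network design with deadlines or
delay. In \emph{Proc.\ FOCS}, 2020.

\bibitem{bec09}
L.~Becchetti, A.~Marchetti-Spaccamela, A.~Vitaletti, P.~Korteweg, M.~Skutella and
L.~Stougie.
Latency-constrained aggregation in sensor networks.
\emph{ACM Trans.\ Algorithms}, 6, 2009.

\bibitem{bie16}
M.~Bienkowski, M.~B\"ohm, J.~Byrka, M.~Chrobak, C.~D\"urr, L.~Folwarczn\'y, \L.~Je\.z,
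J.~Sgall, N.~K.~Thang and P.~Vesel\'y.
Online algorithms for multi-level aggregation.
In \emph{Proc.\ ESA}, 2016. Journal version in \emph{Oper.\ Res.}, 68, 2020.

\bibitem{bie21}
M.~Bienkowski, M.~B\"ohm, J.~Byrka, M.~Chrobak, C.~D\"urr, L.~Folwarczn\'y, \L.~Je\.z,
J.~Sgall, N.~K.~Thang and P.~Vesel\'y.
New results on multi-level aggregation.
\emph{Theoret.\ Comput.\ Sci.}, 861, 2021.

\bibitem{bfnt17}
N.~Buchbinder, M.~Feldman, J.~Naor and O.~Talmon.
$O(\mathrm{depth})$-competitive algorithm for online multi-level aggregation.
In \emph{Proc.\ SODA}, 2017.

\bibitem{bklms08}
N.~Buchbinder, T.~Kimbrel, R.~Levi, K.~Makarychev and M.~Sviridenko.
Online make-to-order joint replenishment model: primal dual competitive algorithms.
In \emph{Proc.\ SODA}, 2008.

\bibitem{dgs01}
D.~R.~Dooly, S.~A.~Goldman and S.~D.~Scott.
On-line analysis of the TCP acknowledgment delay problem.
\emph{J.~ACM}, 48, 2001.

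\bibitem{fg11}
U.~Faigle and M.~Grabisch.
A discrete Choquet integral for ordered systems.
\emph{Fuzzy Sets and Systems}, 168, 2011.

\bibitem{fen94}
P.~M.~Fenwick.
A new data structure for cumulative frequency tables.
\emph{Software: Practice and Experience}, 24, 1994.

\bibitem{mcm21}
J.~McMahan.
A $D$-competitive algorithm for the multilevel aggregation problem with deadlines.
arXiv preprint, 2021.

\bibitem{st83}
D.~D.~Sleator and R.~E.~Tarjan.
A data structure for dynamic trees.
\emph{J.~Comput.\ System Sci.}, 26, 1983.

\bibitem{tl25}
A.~Turoczy and Y.-S.~Lin.
Improved and parameterized algorithms for online multi-level aggregation: a memory-based
approach. arXiv preprint, 2025.

\end{thebibliography}

\end{document}
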